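\documentclass{amsart}
\usepackage{amssymb}
\usepackage{enumerate}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{defn}[thm]{Definition}
\newtheorem{hypothesis}[thm]{Hypothesis}
\newtheorem{notation}[thm]{Notation}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Longest self-avoiding paths]{Longest self-avoiding paths in the traces
of three-dimensional random walk and Brownian motion}
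\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{60J65, 60G50, 60G17, 05C38, 54F15}

\keywords{Random walk trace, longest path, labyrinth dimension, cut time,
intersection exponent, Menger's theorem, occupation measure}

\begin{abstract}
The trace of an $n$-step simple random walk on $\Z^3$ is the graph formed by
the sites it visits and the edges it traverses. Writing $L_n$ for the length of
the longest self-avoiding path in this graph, we show that $L_n/n$ converges
almost surely to a strictly positive constant. By contrast, chronological loop
erasure leaves only $n^{5/6+o(1)}$ steps or fewer. We also show that for every
$\eps>0$ the range of a Brownian motion in $\R^3$ run for unit time almost
surely contains a simple arc on which the motion spends time greater than
$1-\eps$. Both results come from a procedure for rewiring a path at its
self-intersections. The procedure rests on Menger's theorem and on Lawler's
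bound $\xi>1/2$ for the intersection exponent.
\end{abstract}

\maketitle

\section{Introduction}
\label{sec:intro}

An \emph{arc} is a set homeomorphic to $[0,1]$. The range of a continuous path
with distinct endpoints contains an arc joining those endpoints, and if the path
intersects itself there may be many such arcs, of very different sizes. In the
same way the \emph{trace} of a walk on a lattice, that is, the graph of visited
sites and traversed edges, may contain self-avoiding paths of very different
lengths.

Burdzy introduced two quantities that describe the extremes: the infimum of the
Hausdorff dimensions of the arcs in a set is its \emph{percolation dimension}
\cite{Bur90}, and the supremum is its \emph{labyrinth dimension} \cite{Bur95}.
He proved in \cite{Bur95}, as a consequence of a stronger statement, that the
planar Brownian trace has labyrinth dimension $2$. In dimensions four and higher
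the Brownian trace is itself an arc.

In three dimensions a good deal is known about small arcs. The percolation
dimension lies strictly between $1$ and $2$ \cite{Law96a,Far98}, and Shiraishi
\cite{Shi26} has recently identified the least dimension of an arc joining the
endpoints in terms of a graph distance exponent; see \cite{SLD26} for
simulations. There is also a large literature on the particular path obtained by
erasing loops chronologically \cite{Law80,Law99,Koz07,Shi18,SS18}. This path has
a growth exponent $\beta\in(1,5/3]$, so that it retains about $n^{\beta/2}$ of
the $n$ steps of the walk. We know of no better lower bound in the literature
for the size of the largest self-avoiding path in the trace.

Our subject is how large that path can be. The range of an $n$-step walk on
$\Z^3$ has size of order $n$, but the walk has loops on every scale, and a
procedure that removes self-intersections at the cost of a fixed proportion of
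the walk on each scale loses a power of $n$. A cost per scale that merely tends
to zero would give the right exponent, but still not the right order. We show
that the costs can be made summable.

\begin{thm}
\label{thm:walk}
Let $L_n$ be the largest number of edges in a self-avoiding path contained in
the trace of the first $n$ steps of a simple random walk on $\Z^3$. There is a
constant $\lambda\in(0,1)$ such that
\[
\lim_{n\to\infty}\frac{L_n}{n}=\lambda\quad\text{a.s.}
\]
\end{thm}

\begin{thm}
\label{thm:bm}
Let $(w_t)_{t\ge0}$ be a Brownian motion in $\R^3$. Almost surely, for every
$\eps>0$ there is an arc $\Gamma\subseteq w[0,1]$ such that the set
$\{t\in[0,1]:w_t\in\Gamma\}$ has Lebesgue measure greater than $1-\eps$.
\end{thm}

The reason is as follows. Suppose that the path runs from $x$ to $x'$ through
some small region, makes a long excursion, and then runs through the region
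again from $y$ to $y'$. By Menger's theorem, the two passages can be replaced by
two disjoint arcs from $\{x,y'\}$ to $\{x',y\}$ unless a single point cuts both
of them. Whichever way the two arcs pair up their ends, the long excursion
survives, although it may have to be traversed backwards. This is the switch
used by Kotzig \cite{Kot68} for Euler tours with forbidden transitions. Now, two
passages of diameter $R$ on $\Z^3$ have about $R$ sites in common, and each of
these cuts both passages with probability about $R^{-2\xi}$, where $\xi$ is the
intersection exponent. Lawler \cite{Law98} proved that $\xi>1/2$, and so the
obstruction is rare on large scales. The use of this exponent to rule out double
cut points goes back to Burdzy and Lawler \cite{BL90}, and arcs are rerouted
around double points for a different purpose in \cite{Shi26}.

The difficulty is that the self-intersections are not confined to isolated
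regions with two passages each, and a switch in one place may use up the detours
needed for a switch in another. We therefore cover most of the time axis by
short pieces of path, called beads, which meet the rest of the path only at
their ends. We then prove a deterministic result that makes all the pieces
between the beads disjoint while keeping the beads on a single arc. Its
hypotheses involve only two length scales, however many pieces there are, and
this is what makes the losses summable on the lattice.

Section~\ref{sec:prelim} fixes notation and lists the known estimates that we
use. In Section~\ref{sec:walk} we state the result that takes us from one scale
to the next, Theorem~\ref{thm:step}, and deduce Theorem~\ref{thm:walk} from it.
Theorem~\ref{thm:bm} is deduced in Section~\ref{sec:bm}. The beads are
constructed in Section~\ref{sec:cover}, and Theorem~\ref{thm:step} is proved in
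Section~\ref{sec:gaps}. The deterministic result, which does not depend on the
earlier sections, is left to Section~\ref{sec:facts}.

\section{Definitions and preliminary results}
\label{sec:prelim}

\subsection{Basic definitions}

A \emph{curve} is the image of a continuous map from $[0,1]$ to $\R^3$. A
connected finite union of curves is a curve. A curve is locally connected, and
each of its connected, relatively open subsets is arcwise connected
\cite{Why42}. We write $D(x,r)$ for the open ball with center $x$ and radius
$r$, and $|J|$ for the Lebesgue measure of $J\subseteq\R$. A \emph{cell} of
length $N$ is an interval $[nN,(n+1)N]$ with $n\in\Z$.

\begin{hypothesis}
\label{H:standing}
Throughout, $w=(w_t)_{t\in\R}$ satisfies $w_0=0$ and is either
\begin{itemize}
\item a two-sided Brownian motion in $\R^3$ (the \emph{Brownian case}), or
\item a two-sided simple random walk on $\Z^3$, interpolated linearly between
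integer times (the \emph{lattice case}).
\end{itemize}
\end{hypothesis}

The letters $c$ and $C$ stand for positive absolute constants whose values may
change from one appearance to the next. A time $t$ is \emph{simple} if
$w_s\ne w_t$ for all $s\ne t$. It is a \emph{cut time on} $[a,b]$ if $a<t<b$ and
the sets $w[a,t)$, $\{w_t\}$ and $w(t,b]$ are pairwise disjoint. An interval
$[s,t]$ with $s<t$ and $w_s=w_t$ is a \emph{loop}.

\subsection{Intersection estimates}

In the lattice case, the deterministic times in this subsection are positive
integers, the points are lattice points, and the radii are at least $1$.

The following facts are standard -- see \cite{Law91,MP10}. The density, or
probability mass function, $p_\tau$ of $w_\tau$ satisfies
\begin{equation}
\label{eq:density}
p_\tau(y)\le C\tau^{-3/2},
\end{equation}
and
\begin{gather}
\P\{\diam w[0,\tau]\ge z\sqrt\tau\}\le Ce^{-cz^2},\quad z>0,
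\label{eq:diam}\\
\P\{|w_t|\le\rho\text{ for some }t\ge\tau\}\le C\rho/\sqrt\tau.
\label{eq:return}
\end{gather}
Also, two independent paths of duration $\tau$ started within distance
$4\sqrt\tau$ of each other intersect with probability at least $c$, provided in
the lattice case that $\tau$ is large.

The next result is due to Lawler.

\begin{thm}
\label{thm:lawler}
There are constants $\xi\in(1/2,1)$ and $\delta>0$ for which the following hold.
\begin{itemize}
\item[(a)] Let $r\le R$. Two independent paths that start within distance $r$ of
the origin and are stopped on leaving $D(0,R)$ are disjoint with probability at
most $C(r/R)^\xi$.
\item[(b)] With probability at least $c$ there is a cut time on $[0,L]$ that
belongs to $[\delta L,(1-\delta)L]$. In the lattice case this holds for large
$L$, and the cut time may be taken in $\Z+\frac12$.
\end{itemize}
\end{thm}

Part (a) is proved in \cite{Law96a} for Brownian motion and in \cite{Law96b} for
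random walk, and the bounds on $\xi$ are in \cite{BL90,Law98}. For (b) in the
Brownian case, the times $t$ with $w[0,t)\cap w(t,1]=\emptyset$, which were
discovered in \cite{Bur89}, form a set of dimension $1-\xi/2>1/2$
\cite{Law96a}, while the times that are not simple form a set of dimension $1/2$
\cite[Chapter~9]{MP10}. For (b) in the lattice case, it is shown in
\cite{Law96b} that with probability at least $c$ there are at least
$cL^{1-\xi/2}$ integers $j$ with $w[0,j]\cap w[j+1,L]=\emptyset$. By (a), the
expected number of them within $\delta L$ of $0$ or $L$ is
$O((\delta L)^{1-\xi/2})$.

Fix from now on a number $\zeta$ with $1/4<\zeta<\xi/2$.

\begin{cor}
\label{cor:twoarms}
Let $w'$ be an independent copy of $w$. If $|y|\le\rho$ and
$\sigma\le\rho^2\le\tau/2$, then
\[
\P\{w[\sigma,\tau]\cap(y+w'[\sigma,\tau])=\emptyset\}\le C(\rho^2/\tau)^\zeta.
\]
\end{cor}

\begin{proof}
Condition on both paths up to time $\sigma$, and put
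$r:=\rho\vee|w_\sigma-y-w'_\sigma|$. When $\tau/r^2$ is large, set
$R:=\sqrt\tau/\log(\tau/r^2)$. Both paths leave $D(w_\sigma,R)$ during
$[\sigma,\tau]$ except with probability $Ce^{-c\tau/R^2}$.
Theorem~\ref{thm:lawler}(a) therefore bounds the conditional probability by
$C(r^2/\tau)^\zeta$, and this bound is trivial when $\tau/r^2$ is not large.
Finally, $\E[r^{2\zeta}]\le C\rho^{2\zeta}$.
\end{proof}

\subsection{Beads}

We borrow the following name from \cite{Vir03}, where it is used for the pieces
between the cut points of a planar excursion.

\begin{defn}
An interval $B=[a,b]$ with $a<b$ is a \emph{bead} if $a$ and $b$ are simple and
$w(B)\cap w(\R\setminus B)=\emptyset$.
\end{defn}

The path before a bead is allowed to meet the path after it. Note that the
intersection of two beads is a bead whenever it has positive length.

\begin{lem}
\label{lem:cross}
Let $B=[a,b]$ be a bead, let $I\supseteq B$ be a compact interval, and let
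$\Gamma\subseteq w(I)$ be an arc with neither end in $w(a,b)$. Then either
$\Gamma$ misses $w(a,b)$, or $\Gamma\cap w(B)$ is a subarc from $w_a$ to $w_b$.
\end{lem}

\begin{proof}
The set $w(a,b)$ is the complement in $w(I)$ of the compact set
$w(I\setminus(a,b))$. It is therefore relatively open, and its relative boundary
is contained in $\{w_a,w_b\}$. Each component of $\Gamma\cap w(a,b)$ is thus an
open subarc with ends $w_a$ and $w_b$, and $\Gamma$ has at most one such subarc.
\end{proof}

In the second case we say that $\Gamma$ \emph{crosses} $B$. If we then replace
$\Gamma\cap w(B)$ by any other arc in $w(B)$ from $w_a$ to $w_b$, the result is
again an arc.

\section{The growth rate of the longest path}
\label{sec:walk}

Both of the theorems in the Introduction follow from the next result, whose
proof occupies Sections~\ref{sec:cover}--\ref{sec:facts}.

\begin{thm}
\label{thm:step}
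Let $h$ be a sufficiently large even integer and let $T$ be an integer power of
$2$. In the lattice case suppose that $T\ge2^{h^{26}}$. There is a random,
locally finite family $\cB=\cB(T,h)$ of pairwise disjoint beads with the
following properties.
\begin{itemize}
\item[(a)] Each member of $\cB$ lies in a cell of length $2^{-h}T$, and in the
lattice case its endpoints are in $\Z+\frac12$. The family is a function of the
increments of $w$, and this function commutes with time shifts by $T$.
\item[(b)] $\E\bigl|[0,T]\setminus\bigcup\cB\bigr|\le e^{-ch}\,T$.
\item[(c)] Let $I=[u,v]$ be an interval of length at most $T$. Suppose that $I$
is a bead, or that $I$ begins with a member of $\cB$ and ends with a member of
$\cB$. Then $w(I)$ contains an arc from $w_u$ to $w_v$ that crosses $I\cap B$
for every $B\in\cB$ with $|I\cap B|>0$.
\end{itemize}
\end{thm}

Part (c) holds for all such intervals simultaneously. We can therefore iterate
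it without knowing anything about the distribution of the path inside a bead.

\begin{notation}
For families $\cP$ and $\cB$ of pairwise disjoint beads, write $\cP\wedge\cB$
for the family of those intersections $P\cap B$, with $P\in\cP$ and $B\in\cB$,
that have positive length.
\end{notation}

\begin{cor}
\label{cor:refine}
Suppose that an arc crosses each member of a finite family $\cP$ of pairwise
disjoint beads of length at most $T$. Then its subarcs in the sets $w(P)$,
$P\in\cP$, can be replaced so that the new arc crosses each member of
$\cP\wedge\cB(T,h)$.
\end{cor}

\begin{proof}
Apply Theorem~\ref{thm:step}(c) to each $P\in\cP$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:walk}]
For large $j$, let $h_j$ be the largest even integer with $h_j^{26}\le j$, and
set $\cB_j:=\cB(2^j,h_j)$. Put
\[
M_j:=\sup_{N\in\{1,2,\ldots\}}\frac{1}{N2^j}
\Bigl|[0,N2^j]\setminus\bigcup\cB_j\Bigr|.
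\]
By the maximal ergodic inequality and Theorem~\ref{thm:step}(b),
$\P\{M_j>e^{-ch_j/2}\}\le e^{-ch_j/2}$. These bounds are summable in $j$, and
hence
\begin{equation}
\label{eq:eta}
\eta_j:=3\sum_{i\ge j}M_i\longrightarrow0\quad\text{a.s.\ as }j\to\infty.
\end{equation}

For a bead $B=[a,b]$, let $\Lambda(B)$ be the greatest length of an arc in
$w(B)$ from $w_a$ to $w_b$. Because $w$ moves at unit speed,
$\Lambda(B)\le|B|$. By the ergodic theorem there are constants $\lambda_j$ such
that
\[
\frac1n\Sigma_{j,n}\longrightarrow\lambda_j\quad\text{a.s.},
\qquad\text{where}\quad
\Sigma_{j,n}:=\sum_{B\in\cB_j,\ B\subseteq[0,n]}\Lambda(B).
\]
Fix $j$, take $n$ large, and define $k$ by $2^{k-1}<n\le2^k$. For $j\le i\le k$
we have
\begin{equation}
\label{eq:uncovered}
\Bigl|[0,n]\setminus\bigcup\cB_i\Bigr|\le(n+2^i)M_i\le3nM_i.
\end{equation}

Consider first a longest self-avoiding path. Lemma~\ref{lem:cross} applies to it
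for all but at most two of the members of $\cB_j$ in $[0,n]$, and at most one
member of $\cB_j$ straddles $n$. Thus
\begin{equation}
\label{eq:upper}
L_n\le\Sigma_{j,n}+n\eta_j+3\cdot2^j.
\end{equation}

For the opposite bound, apply Theorem~\ref{thm:step}(c) to the smallest interval
that contains all the members of $\cB_k$ lying in $[0,n]$. Then apply
Corollary~\ref{cor:refine} with $\cB_{k-1},\cB_{k-2},\ldots,\cB_j$ in turn. This
produces an arc in $w[0,n]$ that crosses each member of a family $\cP$ of
disjoint beads. Each of these beads lies in a member of $\cB_j$, and by
\eqref{eq:uncovered}
\[
U:=\Bigl|[0,n]\setminus\bigcup\cP\Bigr|\le n\eta_j+2^{k-h_k}=n\eta_j+o(n).
\]
Replace each crossing by a longest one, and discard the incomplete edges at the
two ends of the arc. We obtain
\begin{equation}
\label{eq:lower}
L_n+2\ge\sum_{P\in\cP}\Lambda(P).
\end{equation}
Lemma~\ref{lem:cross} shows that for $B\in\cB_j$
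\[
\Lambda(B)\le\sum_{P\in\cP,\ P\subseteq B}\Lambda(P)
+\Bigl|B\setminus\bigcup\cP\Bigr|,
\]
and so $L_n+2\ge\Sigma_{j,n}-U$. Together with \eqref{eq:upper} this gives
\[
\limsup_{n\to\infty}\Bigl|\frac{L_n}{n}-\lambda_j\Bigr|\le\eta_j
\quad\text{a.s.}
\]
By \eqref{eq:eta}, the constants $\lambda_j$ converge to a limit $\lambda$, and
$L_n/n\to\lambda$ a.s.

The endpoints of each $P\in\cP$ are mapped to the midpoints of two distinct
edges, so $\Lambda(P)\ge1\ge2^{-j}|P|$. It follows from \eqref{eq:lower} that
$\lambda\ge2^{-j}(1-\eta_j)$ a.s.\ for every large $j$, and hence $\lambda>0$.
Lastly, $L_n$ is less than the number of sites visited, so $\lambda$ is at most
the probability that the walk never returns to its starting point \cite{DE51}.
\end{proof}

\begin{remark}
In dimensions five and higher the cut times of the walk have positive density,
and linear growth of $L_n$ is immediate. In the plane the whole range has size
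$o(n)$. Our argument does not decide the four-dimensional case, and it gives no
useful numerical lower bound for $\lambda$.
\end{remark}

\section{Arcs in the Brownian trace}
\label{sec:bm}

\begin{proof}[Proof of Theorem~\ref{thm:bm}]
Fix a large even integer $h$, and set $\cB_j:=\cB(2^{-j},h+2j)$ for $j\ge0$. Let
$\cP_0$ consist of the members of $\cB_0$ in $[0,1]$, and put
$\cP_{j+1}:=\cP_j\wedge\cB_{j+1}$. By Theorem~\ref{thm:step}(b), the set
$F_h:=\bigcap_j\bigcup\cP_j$ satisfies
\[
\E\bigl|[0,1]\setminus F_h\bigr|\le\sum_{j\ge0}e^{-c(h+2j)}\le Ce^{-ch}.
\]
Hence $|F_h|\to1$ a.s.\ as $h\to\infty$. It is enough to find an arc in $w[0,1]$
that contains $w(F_h)$, and we may suppose that $F_h\ne\emptyset$.

Theorem~\ref{thm:step}(c) and Corollary~\ref{cor:refine} give arcs
$\Gamma_0,\Gamma_1,\ldots$ in $w[0,1]$, all with the same ends, such that
$\Gamma_j$ crosses each member of $\cP_j$ and $\Gamma_{j+1}$ is obtained by
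replacing those crossings. Parametrize each new crossing by the parameter
interval of the one it replaces. As $\max_{P\in\cP_j}\diam w(P)\to0$, the
parametrizations converge uniformly. The image of the limit is a curve that is
contained in
\[
Y_j:=\Gamma_j\cup\bigcup_{P\in\cP_j}w(P)
\]
for every $j$. Let $\Gamma$ be an arc in this curve joining the common ends of
the $\Gamma_j$.

If $[a,b]\in\cP_j$, then $Y_j\setminus w(a,b)$ is the union of two disjoint
closed sets, each of which contains one end of $\Gamma$. Therefore $\Gamma$
meets $w(P)$ for every $j$ and every $P\in\cP_j$. Since $\Gamma$ is closed, it
contains $w(F_h)$.
\end{proof}

\begin{remark}
The occupation measure of $w$ is a constant multiple of the Hausdorff measure on
its range with gauge $r^2\log\log(1/r)$ \cite{CT62}. The arcs in
Theorem~\ref{thm:bm} thus have positive exact Hausdorff measure and, in
particular, dimension $2$. One cannot take $\eps=0$. A closed subset of full
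occupation measure is the whole range, and the range is not an arc, because it
contains arcs of dimension less than $2$ \cite{Far98} while its non-empty open
subsets all have dimension $2$.
\end{remark}

\section{Beads and loops around a typical time}
\label{sec:cover}

We need to cover most of the time axis in two different ways: by beads, which
will be kept, and by loops, which will be erased from the path between the beads
in order to keep three pieces of it from coming together. Loops are erased on
many scales in a similar spirit in \cite{Far98}.

Given $L>0$, write $\pi_s$ for the first coordinate of $w_s/\sqrt L$.

\begin{lem}
\label{lem:gate}
There is a constant $C_1$ such that, with probability at least $c$, we have
$\diam w[0,3L]\le C_1\sqrt L$ and there is a cut time $t$ on $[0,3L]$ satisfying
\begin{equation}
\label{eq:gate}
\begin{aligned}
\pi_0-1&\le\pi_s\le\pi_{3L}-7,&&0\le s\le t,\\
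\pi_0+7&\le\pi_s\le\pi_{3L}+1,&&t\le s\le3L.
\end{aligned}
\end{equation}
In the lattice case this holds for large integers $L$, with $t\in\Z+\frac12$.
\end{lem}

\begin{proof}
By Theorem~\ref{thm:lawler}(b), with probability at least $c$ there is a cut
time $t$ on $[L,2L]$ in $[(1+\delta)L,(2-\delta)L]$. Draw the lines through
$w_L$ and $w_{2L}$ parallel to the first axis. Planar Brownian motion does not
hit points. Hence, using Donsker's theorem in the lattice case, we can choose
$\eta\in(0,1)$ and $C_0$ so that with probability at least $c/2$ the following
hold as well:
\begin{itemize}
\item $\diam w[L,2L]\le C_0\sqrt L$;
\item the first line is at distance at least $\eta\sqrt L$ from
$w[(1+\delta)L,2L]$;
\item the second line is at distance at least $\eta\sqrt L$ from
$w[L,(2-\delta)L]$.
\end{itemize}
In particular, the two lines are at least $\eta\sqrt L$ apart. Let $\mathbf v$
be the vector of length $(C_0+8)/\sqrt L$ in the direction of the first axis.
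The event
\[
|w_{L-s}-w_L+s\mathbf v|\vee|w_{2L+s}-w_{2L}-s\mathbf v|\le\eta\sqrt L/3
\quad\text{for }0\le s\le L
\]
is independent of the previous ones, and its probability is bounded below. When
all these events occur, $t$ is a cut time on $[0,3L]$, the inequalities
\eqref{eq:gate} hold, and the diameter is at most $(3C_0+18)\sqrt L$.
\end{proof}

\begin{prop}
\label{prop:cover}
Let $q$ be a sufficiently large even integer and let $N$ be an integer power of
$2$, with $N\ge2^{q^2}$ in the lattice case. Put $N_i:=2^{-iq}N$. There are
\begin{itemize}
\item[(a)] a random family of pairwise disjoint beads, with endpoints in
$\Z+\frac12$ in the lattice case, and
\item[(b)] a random family of loops with disjoint interiors, such that the loops
in a cell of length $N_1$ are determined by the increments of $w$ over that
cell,
\end{itemize}
each with the following properties. Every member has length at least $N_{q-1}$
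and lies in a cell of length $N_1$. The family is a function of the increments
of $w$ that commutes with shifts by $N$. A cell of length $N_{q-1}$ in $[0,N]$,
chosen uniformly and independently of $w$, lies in the interior of a member with
probability at least $1-e^{-cq}$.
\end{prop}

\begin{proof}
For a cell $Q$, let $Q^-$ and $Q^+$ be the concentric intervals of lengths
$|Q|/4$ and $2^{q/2}|Q|$. For every cell $Q$ of length $N_i$, $1\le i\le q-2$,
we will define an event $E_Q$ and, on that event, an interval $I_Q$ with
$Q^-\subseteq I_Q\subseteq Q$. Both will be determined by the increments over
$Q^+$. Moreover, for every interval $J\subseteq Q^-$, with integer endpoints in
the lattice case, we will have
\begin{equation}
\label{eq:conditional}
\P\{E_Q\mid\text{increments over }J\}\ge c
\quad\text{on the event }\{\diam w(J)\le|Q|^{1/2}\}.
\end{equation}
All choices of times below are made by a fixed measurable selection.

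For (b), let $E_Q$ be the event that the images of the first and last quarters
of $Q$ intersect, and let $I_Q$ be a loop with an endpoint in each of these
quarters. Under the conditioning in \eqref{eq:conditional}, the displacement
over the middle half of $Q$ is at most $2|Q|^{1/2}$ with probability at least
$c$, and the two quarters then intersect with probability at least $c$.

For (a), translate time so that $Q=[0,8L]$ and $Q^-=[3L,5L]$, and put
$C_2:=2C_1+5$. Let $E_Q$ be the event that
\begin{enumerate}[(i)]
\item the event of Lemma~\ref{lem:gate} occurs on $[0,3L]$ and on $[5L,8L]$,
with cut times $a$ and $b$, say;
\item $\diam w[3L,5L]\le5\sqrt L$;
\item no $s\le0$ in $Q^+$ has both $|w_s-w_0|\le C_2\sqrt L$ and
$\pi_s\ge\pi_0+1$;
\item no $s\ge8L$ in $Q^+$ has both $|w_s-w_{8L}|\le C_2\sqrt L$ and
$\pi_s\le\pi_{8L}-1$.
\end{enumerate}
Set $I_Q:=[a,b]$. The four conditions concern disjoint sets of increments.
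Condition (ii) holds if $\diam w(J)\le\sqrt{8L}$ and the two remaining parts of
$Q^-$ have images of diameter at most $\sqrt L$. Conditions (iii) and (iv) have
probability bounded below by transience. This gives \eqref{eq:conditional}.

On $E_Q$ we have $\pi\le\pi_{3L}-7$ on $[0,a]$ and $\pi\ge\pi_{3L}-6$ on
$[3L,8L]$. Thus $a$ is a cut time on $Q$, and so is $b$ by symmetry.
Furthermore, $\pi_0+1\le\pi\le\pi_{8L}-1$ on $[a,b]$, and
$\diam w(Q)\le C_2\sqrt L$. It follows that $I_Q$ is a bead unless the path
comes within $C_2\sqrt L$ of $w_0$ before $Q^+$, or of $w_{8L}$ after $Q^+$. By
\eqref{eq:return}, this has probability at most $C2^{-q/4}$. In case (a) we
discard $I_Q$ when it is not a bead.

In both cases we also discard $I_Q$ if the interior of $Q$ contains an endpoint
of $I_{Q'}$ for some longer cell $Q'$. Any two of the remaining intervals are
nested or have disjoint interiors, and we take the maximal ones as our family.
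In case (a) these are disjoint, because $I_Q$ lies in the interior of $Q$.

Let $Q_{q-1}$ be the uniformly chosen cell, and let $Q_i$ be the cell of length
$N_i$ containing it. Call $i\in\{1,\ldots,q-2\}$ \emph{central} if
$Q_{i+1}^+\subseteq Q_i^-$. The indices are central independently of each other
and of $w$, each with probability at least $1/5$. By \eqref{eq:diam}, we have
$\diam w(Q_{i+1}^+)\le N_i^{1/2}$ for all $i$ except with probability
$Cq\exp(-c2^{q/2})$. Reveal the increments over
$Q_{q-1}^+\subseteq Q_{q-2}^+\subseteq\cdots\subseteq Q_1^+$ in turn and use
\eqref{eq:conditional}. The probability that $E_{Q_i}$ fails for every central
$i$ is at most
\[
(1-c/5)^{q-2}+Cq\exp(-c2^{q/2}).
\]
For $i'<i$, given $w$ and $Q_{i'}$, the interior of $Q_i$ contains an endpoint
of $I_{Q_{i'}}$ with probability at most $2^{1-q}$. The probability that some
$I_{Q_i}$ is discarded is therefore at most $Cq2^{-q/4}+q^22^{1-q}$. Outside
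these exceptional events, $Q_{q-1}$ lies in the interior of a member of the
family.
\end{proof}

\section{The path between the beads}
\label{sec:gaps}

Let $h$ and $T$ be as in Theorem~\ref{thm:step}. For $1\le j\le7$ put
\[
\ell_j:=h^{4j-2},\qquad\tau_j:=2^{-\ell_j}T,\qquad\rho_j:=\ell_j\sqrt{\tau_j}.
\]
The ratios $\tau_{j+1}/\tau_j$ and $\rho_{j+1}/\rho_j$ are as small as we please
when $h$ is large. In the lattice case each $\tau_j$ is an integer.

Let $\cB^*$ be the family of beads given by Proposition~\ref{prop:cover}(a) with
$N=T$ and $q=h$. Its members have length at least $\tau_1$.

Apply Proposition~\ref{prop:cover}(b) with $N=\tau_1$ and $q=h^3$, and let $K$
be the complement of the union of the interiors of the resulting loops. These
loops have length less than $\tau_1$. For this choice $N_{q-1}\ge\tau_2$, and so
the expected proportion of the cells of length $\tau_2$ in $[0,T]$ that meet $K$
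is at most $e^{-ch^3}$.

\subsection{Regular cells}

The two \emph{$j$-arms} at a time $s$ are the sets
\[
w[s-\tau_j,s-\tau_{j+1}]\quad\text{and}\quad w[s+\tau_{j+1},s+\tau_j].
\]

\begin{defn}
The cell $[nT,(n+1)T]$ is \emph{regular} if the following hold for times in
$[(n-1)T,(n+2)T]$.
\begin{itemize}
\item[(R1)] If $1\le j\le7$ and $|s-t|\le10\tau_j$, then $|w_s-w_t|\le\rho_j$.
\item[(R2)] There are no times $s,t,u$, pairwise at least $\tau_1$ apart, such
that $t\in K$ and $|w_s-w_t|\vee|w_u-w_t|\le20\rho_2$.
\item[(R3)] If $2\le j\le5$, $|s-t|\ge3\tau_j$ and $|w_s-w_t|\le30\rho_{j+1}$,
then the four $j$-arms at $s$ and $t$ cannot be divided into two pairs in such a
way that the two arms in each pair are disjoint.
\item[(R4)] No point is visited at four times that are pairwise at least
$\tau_6$ apart.
\end{itemize}
\end{defn}

\begin{lem}
\label{lem:regular}
A cell of length $T$ is regular with probability at least $1-e^{-ch}$.
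\end{lem}

\begin{proof}
By \eqref{eq:diam}, (R1) fails with probability at most
$C\sum_j2^{\ell_j}e^{-c\ell_j^2}$. We bound in turn the probabilities that (R1)
holds and one of the other conditions fails.

Suppose that (R2) fails, and let $s_0,t_0,u_0$ be the left endpoints of cells of
length $\tau_2$ containing $s,t,u$. The positions at these three times are
within $C\rho_2$ of each other, and the cell of $t$ meets $K$. Whether that cell
meets $K$ is determined by the increments within time $\tau_1/8$ of $t_0$. Each
of the two intervals between consecutive members of $\{s_0,t_0,u_0\}$ contains
an interval of length $\tau_1/2$ on which none of those increments lie.
Condition on the increments outside these two shorter intervals and use
\eqref{eq:density} twice. Summing over the cells gives the bound
\[
Ce^{-ch^3}(T/\tau_2)^3\bigl(\rho_2^3\tau_1^{-3/2}\bigr)^2
=Ce^{-ch^3}\,\ell_2^6\,2^{3h^2}.
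\]

Suppose that (R3) fails for some $j$ and $s<t$. Round $s$ and $t$ down to
multiples $s_0$ and $t_0$ of $\tau_{j+1}$. Then $y:=w_{t_0}-w_{s_0}$ satisfies
$|y|\le32\rho_{j+1}$, and the four arms contain the images of the intervals
$s_0\pm[2\tau_{j+1},\tau_j/2]$ and $t_0\pm[2\tau_{j+1},\tau_j/2]$. The four
paths
\[
w_{s_0\pm u}-w_{s_0},\qquad w_{t_0\pm u}-w_{t_0},\qquad0\le u\le\tau_j/2,
\]
are independent. Given them, $y$ has a density or mass function bounded by
$C\tau_j^{-3/2}$, because $t_0-s_0\ge2\tau_j$. For a fixed value of $y$, each of
the three divisions into pairs yields two disjoint pairs with probability at
most $C(\rho_{j+1}^2/\tau_j)^{2\zeta}$, by Corollary~\ref{cor:twoarms}.
Integrating over $y$ and summing over $s_0$ and $t_0$ gives the bound
\[
C(T/\tau_{j+1})^2(\rho_{j+1}^2/\tau_j)^{3/2+2\zeta}
=C\,\ell_{j+1}^{3+4\zeta}\,2^{2\ell_j-(2\zeta-1/2)(\ell_{j+1}-\ell_j)}.
\]
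This is small because $\zeta>1/4$.

If (R4) fails, round the four times down to multiples of $\tau_7$ and use
\eqref{eq:density} three times. This gives the bound
\[
C(T/\tau_7)^4\bigl(\rho_7^3\tau_6^{-3/2}\bigr)^3
=C\,\ell_7^9\,2^{4\ell_6-(\ell_7-\ell_6)/2}.
\]
The sum of all these bounds is at most $e^{-h}$ for large $h$.
\end{proof}

\subsection{Detours near an intersection}

Call an interval $J=[a,b]$ with $a<b$ \emph{shielded} if $a$ and $b$ are simple
and the three sets
\[
w[a-\tau_1,a),\qquad w(J),\qquad w(b,b+\tau_1]
\]
are pairwise disjoint. We refer to $w_a$ and $w_b$ as the \emph{terminals} of
$w(J)$. In this subsection all shielded intervals lie in $[(n-1)T,(n+2)T]$,
where $[nT,(n+1)T]$ is a regular cell.

\begin{lem}
\label{lem:link}
Let $J$ be shielded and let $2\le j\le5$. Suppose that $s,t\in J$ satisfy
$|s-t|\ge3\tau_j$ and $|w_s-w_t|\le30\rho_{j+1}$. Then there are $s',t'\in J$
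with $w_{s'}=w_{t'}$ such that $|s'-s|$ and $|t'-t|$ belong to
$[\tau_{j+1},\tau_j]$.
\end{lem}

\begin{proof}
By (R3), some $j$-arm at $s$ meets some $j$-arm at $t$, at times $s'$ and $t'$,
say. If one of these times were outside $J$, then both would be outside and on
the same side, since $J$ is shielded. That would force $|s-t|\le\tau_j$.
\end{proof}

\begin{defn}
\label{def:avoidable}
Let $W$ be a curve with two distinguished points, called its terminals, and let
$r>0$. A point $x\in W$ other than a terminal is \emph{$r$-avoidable} in $W$ if
there is an $r'\in(0,r)$ for which the following points all lie in one path
component of $(W\cap D(x,r))\setminus\{x\}$: the points of $W$ at distance
exactly $r'$ from $x$, and the terminals at distance less than $r'$ from $x$.
\end{defn}

\begin{lem}
\label{lem:avoid}
Let $J'$ and $J''$ be shielded intervals at distance at least $\tau_1$ from each
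other. Each $x\in w(J')\cap w(J'')$ is $3\rho_3$-avoidable in $w(J')$ or in
$w(J'')$.
\end{lem}

\begin{proof}
Let $V$ be the set of times in $J'\cup J''$ at which $x$ is visited. We first
find $j\in\{3,5\}$ and $V_0\subseteq V$ such that
\begin{itemize}
\item each time in $V$ is at distance less than $\tau_{j+1}$ from $V_0$, and
\item distinct times in $V_0$ are at least $10\tau_j$ apart.
\end{itemize}
Take a maximal subset of $V$ whose elements are at least $\tau_6$ apart. It
meets both $J'$ and $J''$, and by (R4) it has at most three elements. If these
are pairwise at least $10\tau_5$ apart, use this set and $j=5$. Otherwise two of
them are closer than $10\tau_5$ and lie in the same interval; remove one of the
two and use $j=3$.

By (R3), there is at most one time in $V_0$ whose two $j$-arms are disjoint.
Choose $J\in\{J',J''\}$ containing no such time. Set
\[
F:=\{t\in J:\dist(t,V_0)\ge\tau_{j+1}\},
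\]
so that $x\notin w(F)$. For $s\in V_0\cap J$ set
\[
Y_s:=\{w_t:t\in J,\ \tau_{j+1}\le|t-s|\le3\tau_j\}\subseteq w(F).
\]
The two $j$-arms at $s$ meet, and because $J$ is shielded they meet at times
belonging to $J$. Therefore $Y_s$ is a curve, and the endpoints of $J$ belong to
$F$. By Lemma~\ref{lem:link} the sets $Y_s$ meet each other. Their union $Y$ is
thus a curve, and by (R1) it lies within $\rho_j$ of $x$.

Now put $r':=2\rho_{j+1}$, and take $t\in F$ with $|w_t-x|\le r'$. If
$\dist(t,V_0)\le3\tau_j$, then $w_t\in Y$. If not, Lemma~\ref{lem:link} applied
to $t$ and any $s\in V_0\cap J$ gives $t'\in J$ with $|t'-t|\le\tau_j$ and
$w_{t'}\in Y$. The interval between $t$ and $t'$ lies in $F$, and its image lies
within $2\rho_j$ of $x$. In either case $w_t$ is joined to $Y$ in
$(w(J)\cap D(x,3\rho_3))\setminus\{x\}$.

By (R1), every $t\in J$ with $|w_t-x|=r'$ belongs to $F$. So do the endpoints of
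$J$, and the lemma follows.
\end{proof}

\subsection{Completion of the proof}

\begin{proof}[Proof of Theorem~\ref{thm:step}]
Let $\cB$ consist of the members of $\cB^*$ that lie in regular cells. Parts (a)
and (b) follow from Proposition~\ref{prop:cover} and Lemma~\ref{lem:regular}.

Consider (c). There is nothing to prove if $I$ lies in a single member of $\cB$.
Otherwise, remove from $I$ the members of $\cB$, if any, that contain its
endpoints, and let $I'$ be the closure of what remains. If $I$ is a bead, then
so is $I'$. Each removed part of positive length is a bead whose image meets
$w(I')$ only at the common endpoint. It therefore suffices to find an arc in
$w(I')$ that joins the images of the endpoints of $I'$ and crosses the members
$B_1<\cdots<B_m$ of $\cB$ contained in $I'$. We may suppose that $m\ge1$. Then
(R1)--(R4) hold for times in $I'$, because $B_1$ lies in a regular cell and
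$|I'|\le T$.

Let $J_0<\cdots<J_m$ be the closures of the components of
$I'\setminus\bigcup_iB_i$. They are pairwise at least $\tau_1$ apart. Each one
lies between two beads of length at least $\tau_1$, or between one such bead and
an endpoint of the bead $I'$, and so it is shielded.

We apply Proposition~\ref{prop:thread} below with
\[
W_i:=w(J_i),\qquad r:=3\rho_3,\qquad R:=20\rho_2,
\]
taking for $e_i$ an arc in $w(B_i)$ that joins the images of the endpoints of
$B_i$. A loop of length less than $\tau_1$ cannot contain an endpoint of a
shielded interval in its interior. Hence the endpoints of $J_i$ belong to $K$,
and $w(J_i\cap K)$ is a curve containing both terminals of $W_i$. Let $\alpha_i$
be an arc in $w(J_i\cap K)$ between those terminals.

Condition (A) of Proposition~\ref{prop:thread} follows from (R2), and condition
(C) follows from Lemma~\ref{lem:avoid}. For (B), let $s,t\in J_i$ with
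$|w_s-w_t|\le30\rho_3$. If $|s-t|<3\tau_2$, use the path between $s$ and $t$.
Otherwise use the paths from $s$ to $s'$ and from $t'$ to $t$, where $s'$ and
$t'$ are given by Lemma~\ref{lem:link} with $j=2$. By (R1), the resulting curve
has diameter at most $2\rho_2=R/10$.

The arc provided by Proposition~\ref{prop:thread} contains every $e_i$, and so
it crosses every $B_i$.
\end{proof}

\section{Some facts about arcs in curves}
\label{sec:facts}

This section is deterministic. We use the following case of Menger's theorem for
locally connected continua \cite{Nob32,Why48}.

\begin{thm}
\label{thm:menger}
Let $Z$ and $Z'$ be disjoint closed subsets of a curve $G$. If no point of $G$
lies on every arc in $G$ from $Z$ to $Z'$, then $G$ contains two disjoint arcs
from $Z$ to $Z'$.
\end{thm}

We also use the following observation. If $G$ is a curve, $x\in G$, and $O$ is a
component of $G\setminus\{x\}$, then $O$ is relatively open with boundary
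$\{x\}$. Since an arc cannot pass through $x$ twice,
\begin{equation}
\label{eq:noentry}
\text{an arc in $G$ with neither end in $O$ does not meet $O$.}
\end{equation}

\begin{lem}
\label{lem:split}
Let $a$ and $b$ be distinct points of a curve $G$, and let $E$ be the set of
points, including $a$ and $b$, that lie on every arc in $G$ from $a$ to $b$.
Call two points of $G\setminus E$ equivalent if they lie in the same component
of $G\setminus\{x\}$ for every $x\in E$. Suppose we are given finitely many
pairs of distinct equivalent points, with different pairs in different classes.

Then we can join some of the pairs by arcs in $G$, number the others as
$(p_1,q_1),\ldots,(p_n,q_n)$, and arrange that the following hold.
\begin{itemize}
\item[(a)] The joining arcs are disjoint from each other and from every arc in
$G$ from $a$ to $b$.
\item[(b)] If $n\ge1$, there are distinct points $a=x_0,x_1,\ldots,x_n=b$ and
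disjoint sets $G_1,\ldots,G_n\subseteq G$, which contain none of these points
and meet none of the joining arcs, with the following property. Whenever
$x_{l-1},x_l,p_l,q_l$ are divided into two sets $Z$ and $Z'$, each containing
one of $x_{l-1},x_l$ and one of $p_l,q_l$, there are two disjoint arcs from $Z$
to $Z'$ in $G_l\cup\{x_{l-1},x_l\}$.
\end{itemize}
\end{lem}

\begin{proof}
Call a set \emph{pendant} if, for some $x\in E$, it is a component of
$G\setminus\{x\}$ that contains neither $a$ nor $b$. By \eqref{eq:noentry}, a
pendant set misses every arc from $a$ to $b$, and hence it misses $E$. It is
connected, so its points are equivalent to each other, and it is a component of
some $G\setminus\{x\}$, so it is a whole equivalence class. Join each pair that
lies in a pendant set by an arc in that set. Then (a) holds.

Order $E$ along an arc from $a$ to $b$. For $x\in E$, each remaining pair lies
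either in the component of $G\setminus\{x\}$ containing $a$, which we call the
$a$-side of $x$, or in the one containing $b$, the $b$-side. If $x<x'$, then
$x'$ is on the $b$-side of $x$, and hence the $a$-side of $x$ is contained in
the $a$-side of $x'$. For a remaining pair, the set of $x\in E$ that have the
pair on their $a$-side is therefore a final segment of $E$, and it contains $b$
but not $a$. Different pairs give different segments. We can thus number the
pairs and choose $a=x_0<x_1<\cdots<x_n=b$ in $E$ so that $(p_l,q_l)$ is on the
$b$-side of $x_{l-1}$ and on the $a$-side of $x_l$.

Let $G_l$ be the set of points that are on the $b$-side of $x_{l-1}$, on the
$a$-side of $x_l$, and in no pendant set. These sets are disjoint and contain
none of $x_0,\ldots,x_n$. By \eqref{eq:noentry}, an arc in $G$ between two of
the points $x_{l-1},x_l,p_l,q_l$ lies in $G_l\cup\{x_{l-1},x_l\}$.

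Suppose that a point $y$ lies on every arc in $G$ from $Z$ to $Z'$. Then $y$
lies on every arc from $x_{l-1}$ to $x_l$, and so $y\in E$. But $y$ also lies on
every arc from $p_l$ to $q_l$, which contradicts the equivalence of these two
points. Part (b) now follows from Theorem~\ref{thm:menger}.
\end{proof}

Recall Definition~\ref{def:avoidable}. Suppose that $x$ is $r$-avoidable in $W$,
and that $\alpha$ is an arc in $W$ each of whose ends is a terminal or is at
distance at least $r$ from $x$. Then
\begin{equation}
\label{eq:detour}
\text{the ends of $\alpha$ are joined by a path in }
\bigl(\alpha\cup(W\cap D(x,r))\bigr)\setminus\{x\}.
\end{equation}
Indeed, we need only reroute $\alpha$ between its first and last points in the
closed ball of radius $r'$ about $x$.

\begin{prop}
\label{prop:thread}
Let $W_0,\ldots,W_m$ be curves. Suppose that $W_i$ has distinct terminals $a_i$
and $b_i$ that belong to no other $W_j$, and let $\alpha_i$ be an arc in $W_i$
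from $a_i$ to $b_i$. Let $e_1,\ldots,e_m$ be disjoint arcs such that $e_i$ joins
$b_{i-1}$ to $a_i$ and meets $\bigcup_jW_j$ only at its ends. For $i<k$ put
$X_{ik}:=W_i\cap\alpha_k$. Suppose that $0<r\le R/100$ and that the following
hold.
\begin{itemize}
\item[(A)] $\dist(X_{ik},W_j)>R$ whenever $j\notin\{i,k\}$.
\item[(B)] Any two points of $W_i$ within distance $10r$ of each other lie on a
curve in $W_i$ of diameter at most $R/10$.
\item[(C)] Each point of $X_{ik}$ is $r$-avoidable in $W_i$ or in $W_k$.
\end{itemize}
Then $\bigcup_iW_i\cup\bigcup_ie_i$ contains an arc from $a_0$ to $b_m$ that
contains $e_1,\ldots,e_m$.
\end{prop}

\begin{proof}
We add the curves one at a time. To keep the detours that will be needed later,
we first set aside some parts of each curve, and we make sure that our arc
passes through each of them at most once.

\medskip\noindent
{\bf Step 1:} {\em The reserved sets.}

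For $i<k$, cut $W_i$ into finitely many curves of diameter less than $R/12$, and
take the union of those that come within $R/4$ of $X_{ik}$. Call a component $S$
of this union a \emph{reserve of type $(i,k)$} if $X_S:=S\cap X_{ik}$ is
non-empty. There are finitely many reserves, each is a curve, and those of type
$(i,k)$ cover $X_{ik}$. By (B),
\begin{equation}
\label{eq:reserve}
\text{every point of $W_i$ within $10r$ of $X_S$ belongs to $S$.}
\end{equation}
Put
\[
N_S:=S\cup\{y\in W_k:\dist(y,X_S)\le2r\}.
\]
This set lies within $R/3$ of $X_{ik}$. The sets $N_S$ are pairwise disjoint, by
\eqref{eq:reserve} for reserves of the same type and by (A) for reserves of
different types. For the same reasons,
\begin{equation}
\label{eq:NS}
N_S\cap W_i=S\quad\text{and}\quad N_S\cap W_j=\emptyset\text{ for }
j\notin\{i,k\}.
\end{equation}

Say that an arc \emph{respects} $S$ if its intersection with $S$ is empty or is
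a subarc, possibly a single point, each of whose ends is a terminal of $W_i$ or
is at distance at least $10r$ from $X_S$. We show by induction on $k$ that there
is an arc
\[
\Gamma_k\subseteq W_0\cup\cdots\cup W_k\cup e_1\cup\cdots\cup e_k
\]
from $a_0$ to $b_k$ that contains $e_1,\ldots,e_k$ and respects every reserve of
type $(i,j)$ with $i\le k<j$. The case $k=m$ is the proposition.

\medskip\noindent
{\bf Step 2:} {\em Preparing the new arc.}

Follow $\alpha_k$ until it first meets a reserve of some type $(k,j)$. Go from
there, by an arc in that reserve, to the last point of $\alpha_k$ in the
reserve, and continue in the same way. This gives an arc $\alpha$ in $W_k$ from
$a_k$ to $b_k$. Each point at which it enters or leaves one of these reserves is
a terminal or a limit of points of $W_k$ outside the reserve. By
\eqref{eq:reserve}, $\alpha$ respects all reserves of the types $(k,j)$. When
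$k=0$ we take $\Gamma_0:=\alpha$.

Suppose now that $k\ge1$ and that $\Gamma_{k-1}$ has been constructed. The path
that follows $\Gamma_{k-1}$, then $e_k$, and then $\alpha$ fails to be injective
only at the points of $\Gamma_{k-1}\cap\alpha$. By \eqref{eq:NS}, we have
$\alpha\cap W_i\subseteq X_{ik}$ for $i<k$. Each of these points therefore
belongs to $X_S$ for a reserve $S$ of some type $(i,k)$. Call the reserves that
arise in this way \emph{active}.

\medskip\noindent
{\bf Step 3:} {\em No point obstructs both arcs.}

Fix an active reserve $S$ of type $(i,k)$. The subarc $\Gamma_{k-1}\cap S$
contains a point of $X_S$, which cannot be one of its ends. Its ends $a$ and $b$
are therefore distinct.

Choose a finite union $H$ of curves in $W_k$ that contains all points of $W_k$
within $r$ of $X_S$ and lies within $3r/2$ of $X_S$. Next, cover the points of
$\alpha$ within $3r/2$ of $X_S$ by finitely many disjoint subarcs of $\alpha$
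that lie within $2r$ of $X_S$, and whose ends are terminals of $W_k$ or are at
distance more than $3r/2$ from $X_S$. Form the union of $S$, $H$ and these
subarcs, and let $G$ be its component containing $S$. Then $G$ is a curve in
$N_S$. By \eqref{eq:NS}, $\Gamma_{k-1}\cap G=\Gamma_{k-1}\cap S$. The set
$\alpha\cap G$ is the union of some of the chosen subarcs, which we call
\emph{passages}. The ends of the passages are not in $S$.

Define $E$ and equivalence for $(G,a,b)$ as in Lemma~\ref{lem:split}, and note
that $E\subseteq S$. We claim that the two ends of each passage are equivalent.
Suppose instead that some $x\in E$ separates them in $G$. Then
$x\in\alpha\cap S\subseteq X_S$, and (C) applies. If $x$ is $r$-avoidable in
$W_k$, then \eqref{eq:detour} joins the ends of the passage in
$G\setminus\{x\}$, because $W_k\cap D(x,r)\subseteq H$. If $x$ is $r$-avoidable
in $W_i$, then \eqref{eq:detour} applied to $\Gamma_{k-1}\cap S$ joins $a$ to
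$b$ in $S\setminus\{x\}$, because of \eqref{eq:reserve}. Both conclusions are
impossible, and the claim follows.

\medskip\noindent
{\bf Step 4:} {\em Using each class once.}

Carry out Step 3 for every active reserve. The resulting curves $G$ are
disjoint, and we regard points in different ones as inequivalent. Let $p$ be the
initial point of the first passage along $\alpha$, and let $q$ be the final
point of the last passage whose ends are equivalent to $p$. Delete the part of
$\alpha$ strictly between $p$ and $q$, record the pair $(p,q)$, and repeat with
the passages after $q$. What remains of $\alpha$ meets the curves $G$ only at
the recorded points, and different recorded pairs lie in different classes.

Apply Lemma~\ref{lem:split} to each $G$ and the recorded pairs in it, and insert
the joining arcs. If $n\ge1$, also delete the part of $\Gamma_{k-1}$ strictly
between $a$ and $b$. We now have a route from $a_0$ to $b_k$ made up of finitely
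many arcs and finitely many jumps, and it visits no point twice. Each of the
sets $G_l$ is responsible for exactly two jumps, one between $x_{l-1}$ and $x_l$
and one between $p_l$ and $q_l$. The route meets $G_l$ only at $p_l$ and $q_l$.

\medskip\noindent
{\bf Step 5:} {\em Removing the jumps.}

Take the sets $G_l$ one at a time. Suppose that, in the order and direction of
the current route, the two jumps belonging to $G_l$ are from $x$ to $x'$ and,
later, from $y$ to $y'$. Apply Lemma~\ref{lem:split}(b) with $Z=\{x,y'\}$ and
$Z'=\{x',y\}$. If the two arcs join $x$ to $x'$ and $y$ to $y'$, substitute them
for the jumps. Otherwise they join $x$ to $y$ and $x'$ to $y'$. In that case go
from $x$ to $y$ by the first arc, follow the route backwards from $y$ to $x'$,
and go from $x'$ to $y'$ by the second arc.

Either way we have a route from $a_0$ to $b_k$ that visits no point twice,
includes all the arcs of the old route, and has the same jumps apart from these
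two. When no jumps remain, the route is an arc $\Gamma_k$ containing
$e_1,\ldots,e_k$.

Finally, let $S'$ be a reserve of type $(i,j)$ with $i\le k<j$. It is disjoint
from all the curves $G$. If $i<k$, then
$\Gamma_k\cap S'=\Gamma_{k-1}\cap S'$ by \eqref{eq:NS}. If $i=k$, then the
subarc $\alpha\cap S'$ was either kept whole or deleted whole in Step 4, and
$\Gamma_k\cap S'$ is that subarc or is empty. Hence $\Gamma_k$ respects $S'$,
and the induction is complete.
\end{proof}

\end{document}
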